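\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ii}{\mathrm i}
\newcommand{\dz}{\partial_z}
\newcommand{\db}{\partial_{\bar z}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}
\title{The Dirac Faber-Krahn Inequality for Planar Domains\\ of Arbitrary Topology, with Sharp Stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Faber-Krahn inequality for planar Dirac operators on all bounded Lipschitz domains, with any number of holes. It holds for every mass $m\geq0$ and every quantum dot boundary parameter $\beta>0$, where $\beta=1$ gives the infinite-mass condition. More precisely, the first positive eigenvalue satisfies
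\[
\lambda_1^+(\Omega;m,\beta)\geq\lambda_1^+(B;m,\beta)+c\,\A(\Omega)^2,
\]
where $B$ is a disk of the same area, $\A$ is the Fraenkel asymmetry, and $c>0$ depends only on $m$, $\beta$ and the area. The exponent $2$ is optimal. The same result holds for the $\bar\partial$-Robin Laplacian. Ammari and Qiu recently obtained the inequality, without remainder, for smooth simply connected domains and $\beta=1$. Our proof keeps a test function $u$ fixed and optimizes over subsets of the plane. Holes are controlled by a parity constraint: along each boundary curve, the product of $u^2$ and the unit tangent has an odd winding number.
\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction and main result}

Let $\Omega\subset\R^2\simeq\C$ be a bounded open set with Lipschitz boundary and outward unit normal $\nu=\nu_1+\ii\nu_2$. We make no assumption on its topology. Given $m\geq0$ and $\beta>0$, we study the Dirac operator
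\begin{equation}\label{eq:op}
D_{\Omega,m,\beta}=\begin{pmatrix}m&-2\ii\dz\\-2\ii\db&-m\end{pmatrix}
\end{equation}
acting on spinors $(u,v)^\top$ that satisfy the quantum dot boundary condition
\begin{equation}\label{eq:bc}
v=\ii\beta\nu u\quad\text{on }\partial\Omega.
\end{equation}
The infinite-mass condition is $\beta=1$. In terms of the usual angle $\theta\in(-\frac\pi2,\frac\pi2)$, one has $\beta=(1-\sin\theta)/\cos\theta$. The self-adjoint realization is recalled in Section~\ref{sec:operator}, and $\lambda_1^+(\Omega;m,\beta)$ denotes its first positive eigenvalue.

We write $B_R(b)$ for the open disk of radius $R$ centered at $b$, and $B_R=B_R(0)$. For a bounded set $E$ of positive area, put
\[
R_E:=\sqrt{|E|/\pi},\qquad \A(E):=\min_{b\in\C}\frac{|E\sd B_{R_E}(b)|}{|E|}\in[0,2).
\]

\begin{theorem}[Quantitative Faber-Krahn inequality]\label{thm:main}
Let $m\geq0$, $\beta>0$ and $R>0$. There is $c=c(m,\beta,R)>0$ such that every bounded Lipschitz open set $\Omega\subset\R^2$ of area $\pi R^2$ satisfies
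\begin{equation}\label{eq:main}
\lambda_1^+(\Omega;m,\beta)\geq\lambda_1^+(B_R;m,\beta)+c\,\A(\Omega)^2.
\end{equation}
In particular, disks are the only minimizers of $\lambda_1^+$ at fixed area. The exponent $2$ cannot be replaced by a smaller one.
\end{theorem}

The map $(u,v)\mapsto(\bar v,\bar u)$ transforms $D_{\Omega,m,\beta}$ into $-D_{\Omega,m,1/\beta}$. Hence the disk is also the unique optimizer for the negative edge of the spectral gap. There is a companion statement for
\begin{equation}\label{eq:mu}
\mu_\Omega(a):=\inf_{0\neq u\in C^\infty(\overline\Omega;\C)}\frac{4\int_\Omega|\db u|^2+a\int_{\partial\Omega}|u|^2}{\int_\Omega|u|^2},\qquad a>0,
\end{equation}
which on $C^2$ domains is the lowest eigenvalue of the $\bar\partial$-Robin Laplacian of \cite{Duran}.

\begin{theorem}\label{thm:robin}
Let $a>0$ and $R>0$. There is $c=c(a,R)>0$ such that
\[
\mu_\Omega(a)\geq\mu_{B_R}(a)+c\,\A(\Omega)^2
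\]
for every bounded Lipschitz open set $\Omega\subset\R^2$ of area $\pi R^2$. The exponent $2$ is again optimal.
\end{theorem}

For simply connected domains, the non-sharp bound $\lambda_1^+(\Omega;0,1)^2\geq2\pi/|\Omega|$ was proved in \cite{BFSVGap}. The optimality of the disk for $m=0$ and $\beta=1$ was conjectured in \cite{ABLO}, where it was supported numerically and shown to imply the Bossel-Daners inequality for the Robin Laplacian \cite{Bossel,Daners}. The general form of the problem is stated by Duran, Mas and Sanz-Perela as \cite[Conjecture 1.1]{DMS}. It concerns all bounded $C^2$ domains, all $m\geq0$ and all $\beta>0$. They prove that it is equivalent to the corresponding conjecture for $\mu_\Omega$ \cite[Conjecture 1.3]{DMS}. They also verify it for a fixed domain when $\beta$ is large, or when $\beta$ is small and the domain is simply connected. Further bounds appear in \cite{DuranBounds,DMSPW}.

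The closest result is that of Ammari and Qiu \cite{AQ}, who prove the inequality and identify its equality case when $\beta=1$ and $\Omega$ is smooth and simply connected. They leave open domains with holes, nonsmooth domains and other boundary parameters. Theorems~\ref{thm:main} and~\ref{thm:robin} treat these three cases, establish both conjectures of \cite{DMS} in full, and add a sharp remainder.

The main obstacle is topological. In \cite{AQ} the upper component of the first eigenspinor is shown to have no zeros, and this yields a sphere-valued map of degree one over a cap. For a general smooth domain, even if the upper component has no zeros, that degree equals the Euler characteristic. It is therefore non-positive as soon as there is a hole.

We use no structural property of eigenspinors. Given any smooth function $u$ that violates the expected inequality, we remove small disks around its zeros and maximize the violation over all subsets of the remaining region. This is a weighted isoperimetric problem, so it has a regular solution $E$. Its first variation bounds the rotation speed of $\tau u^2$ along $\partial E$, where $\tau$ is the unit tangent. The winding numbers of $\tau u^2$ are odd and their sum is known. These two facts imply that an unfavorable winding on an exterior curve is outweighed by the contribution of the holes.

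Several ingredients have precedents. When $\partial E$ is one curve of winding number one, our estimate reduces to the combination of Cauchy-Schwarz, planar isoperimetry and the Riccati equation for $J_1/J_0$ used in \cite[Section 7]{AQ}. Functionals of subsets are central to the Bossel-Daners method, and the use of optimal subsets to obtain a comparison follows the study of isoperimetric profiles, as in \cite{Kleiner}. For holomorphic functions, a sharp isoperimetric inequality valid for squares on multiply connected domains was obtained by Saitoh \cite{Saitoh}, building on Hejhal's work \cite{Hejhal}. It covers the limit $a\to0$ of the inequality for $\mu_\Omega(a)/a$ without remainder, and it suggested the role of $u^2$. The remainder is produced by a penalization in the spirit of \cite{CL}, with a smooth substitute for the asymmetry as in \cite{BDV}. Sharp stability for the scalar Robin Laplacian is proved in \cite{BFNT}.

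Two limitations should be noted. The parity argument is two-dimensional, and we do not resolve the analogous conjecture in $\R^3$ \cite[Conjecture 1.8]{AMSV}. Also, we do not extend the simplicity and non-vanishing statements of \cite{AQ} to domains with holes.

The paper is arranged as follows. Section~\ref{sec:optimal} constructs the optimal subset, and Section~\ref{sec:parity} contains the parity argument. In Section~\ref{sec:comparison} we state a sharp inequality for arbitrary functions, Theorem~\ref{thm:functional}, and deduce the two theorems above. That inequality is proved in Section~\ref{sec:proof}.

\section{Notation and preliminaries}

\subsection{Orientations and sets of finite perimeter}

We use $\dz=\frac12(\partial_x-\ii\partial_y)$ and $\db=\frac12(\partial_x+\ii\partial_y)$. Boundary curves are oriented by $\tau=\ii\nu$, so that the set lies to their left. The curvature $\kappa$ is the arclength derivative of $\arg\tau$, and is positive for a disk. At a boundary point,
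\begin{equation}\label{eq:frame}
2\bar\nu\db=\partial_\nu+\ii\partial_\tau.
\end{equation}
Integrals are taken with respect to area or arclength, according to the domain of integration.

For a set $E$ of finite perimeter with reduced boundary $\partial^*E$, and a continuous weight $U\geq0$, let $P_U(E):=\int_{\partial^*E}U$ and $P:=P_1$. The perimeter inside an open set $G$ is $P(E;G)$. We use the compactness theorem, the Gauss-Green formula, the isoperimetric inequality, the lower semicontinuity of $P_U$, and the inequality
\begin{equation}\label{eq:submod}
P_U(E\cap F)+P_U(E\cup F)\leq P_U(E)+P_U(F);
\end{equation}
see \cite{Maggi}. We also need the planar case of the regularity theorem for almost minimal boundaries.

\begin{theorem}[Tamanini \cite{Tamanini}]\label{thm:tam}
Let $E\subset\R^2$ be a bounded set of finite perimeter. Assume that there are $C,\rho_0>0$ such that
\[
P(E;B_\rho(z))\leq P(F;B_\rho(z))+C\rho^2
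\]
whenever $\rho<\rho_0$ and $E\sd F\Subset B_\rho(z)$. Then $E$ agrees almost everywhere with an open set that, near each of its boundary points, is the subgraph of a $C^1$ function in suitable orthogonal coordinates.
\end{theorem}

\subsection{The Dirac operator and a scalar identity}\label{sec:operator}

Let $\mathcal H$ be the space of spinors $(u,v)^\top\in H^{1/2}(\Omega;\C^2)$ with $\db u,\dz v\in L^2(\Omega)$, equipped with its natural norm. Smooth spinors on $\overline\Omega$ are dense in $\mathcal H$, and the trace extends to a bounded map $\mathcal H\to L^2(\partial\Omega;\C^2)$; see \cite[Section 4]{BHSS} and \cite[Section 3]{BKMP}. In particular, integration by parts is valid in $\mathcal H$.

The operator \eqref{eq:op} is self-adjoint on the subspace of $\mathcal H$ defined by \eqref{eq:bc} \cite[Sections 3 and 6]{BKMP}. Its resolvent is compact, because $H^{1/2}(\Omega)$ embeds compactly in $L^2(\Omega)$. For $C^2$ domains it extends, and hence equals, the self-adjoint $H^1$ realization of \cite{BFSVSA}.

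The following identities are well known; compare \cite{ABLO,DMS}.

\begin{lemma}\label{lem:scalar}
Let $(u,v)^\top$ be an eigenspinor with eigenvalue $\lambda\geq0$. Then $\lambda>m$, the trace of $u$ is nonzero, and
\begin{gather}
\beta\int_{\partial\Omega}|u|^2=(\lambda-m)\int_\Omega|u|^2-(\lambda+m)\int_\Omega|v|^2,\label{eq:balance}\\
4\int_\Omega|\db u|^2+\beta(\lambda+m)\int_{\partial\Omega}|u|^2=(\lambda^2-m^2)\int_\Omega|u|^2.\label{eq:scalar}
\end{gather}
\end{lemma}

\begin{proof}
The eigenvalue equation reads $2\db u=\ii(\lambda+m)v$ and $2\dz v=\ii(\lambda-m)u$. Integration by parts gives
\[
\ii\beta\int_{\partial\Omega}|u|^2=\int_{\partial\Omega}\bar\nu\bar uv
=\int_\Omega\bigl(2\overline{\db u}\,v+2\bar u\,\dz v\bigr),
\]
which is \eqref{eq:balance}. Multiplying \eqref{eq:balance} by $\lambda+m$ yields \eqref{eq:scalar}.

If the trace of $u$ vanished, so would that of $v$. The extension by zero would then be an $L^2$ eigenspinor in the whole plane. Its Fourier transform would be supported in the null set $\{|\xi|^2=\lambda^2-m^2\}$, which is impossible. So the left side of \eqref{eq:balance} is positive, and this forces $\lambda>m$.
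\end{proof}

\subsection{The Bessel quotient}

Let $j_{0,1}<2.41$ be the first positive zero of $J_0$. For $0<R<j_{0,1}$, define
\[
h(R):=\frac{J_1(R)}{J_0(R)},\qquad s_0(R):=\frac{h(R)}{1+h(R)^2}>0.
\]

\begin{lemma}\label{lem:bessel}
On $(0,j_{0,1})$, with $h=h(R)$ and $s_0=s_0(R)$,
\begin{equation}\label{eq:bessel}
h'=(1+h^2)\frac{R-s_0}{R},\qquad R>2s_0,\qquad \frac{R^2}{R-s_0}<R+2s_0.
\end{equation}
In particular, $h$ increases from $0$ to $\infty$. Moreover, $r\mapsto r^2/(r-s_0)$ has positive derivative on $[R,\infty)$.
\end{lemma}

\begin{proof}
The relations $J_0'=-J_1$ and $(RJ_1)'=RJ_0$ give $h'=1+h^2-h/R$, which is the first formula. They also give
\[
\bigl(R^2(J_0^2+J_1^2)-2RJ_0J_1\bigr)'=2RJ_1^2.
\]
Integrating from $0$, we obtain $R>2J_0J_1/(J_0^2+J_1^2)=2s_0$. The last inequality in \eqref{eq:bessel} follows from $(R+2s_0)(R-s_0)=R^2+s_0(R-2s_0)$. Finally, the derivative of $r^2/(r-s_0)$ is $r(r-2s_0)/(r-s_0)^2$.
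\end{proof}

\section{Optimal subsets for a fixed function}\label{sec:optimal}

In this section we show that any failure of the inequality
\begin{equation}\label{eq:target}
\int_\Omega\bigl(|u|^2-4|\db u|^2\bigr)\leq\alpha(\Omega)\int_{\partial^*\Omega}|u|^2
\end{equation}
produces a regular set whose boundary curves obey a numerical constraint. The model coefficient is $\alpha(E)=h(R_E)$. For this choice, $\Omega=B_R$ and $u=J_0(|z|)$ give equality. The stability estimate requires a perturbation of it.

A function $\alpha$ on the bounded measurable sets $E$ with $0<R_E<j_{0,1}$ is called \emph{admissible} if it has two properties:
\begin{itemize}
\item $\alpha(E)\geq\frac12h(R_E)$ for all $E$;
\item $|\alpha(E)-\alpha(F)|\leq C_I|E\sd F|$ whenever $R_E$ and $R_F$ lie in a compact interval $I\subset(0,j_{0,1})$.
\end{itemize}
A positive continuous function $w$ on $\overline E$ is called a \emph{decrement} of $\alpha$ at $E$ if
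\begin{equation}\label{eq:decrement}
\alpha(E')\leq\alpha(E)-\int_{E\setminus E'}w+o(|E\setminus E'|)
\qquad\text{for }E'\subset E,\ |E\setminus E'|\to0.
\end{equation}

\begin{proposition}\label{prop:optimal}
Let $\alpha$ be admissible. Suppose that \eqref{eq:target} fails for some function in $C^\infty(\C;\C)$ and some bounded set $\Omega$ of finite perimeter with $0<R_\Omega<j_{0,1}$. Then there are a bounded open set $E$ with $0<R_E<j_{0,1}$ and a smooth function $u$ without zeros on $\overline E$ such that the following holds.

The set $E$ has $C^{1,1}$ boundary, consisting of finitely many disjoint Jordan curves $\Gamma_\ell$. Let $2\pi r_\ell$ be the length of $\Gamma_\ell$, let $n_\ell$ be the winding number of $\tau u^2$ along $\Gamma_\ell$, and put $s:=\alpha(E)/(1+\alpha(E)^2)$. If $w$ is a decrement of $\alpha$ at $E$, then $r_\ell>n_\ell s$ for every $\ell$, and
\begin{equation}\label{eq:key}
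\sum_\ell\frac{\bigl(\int_{\Gamma_\ell}\sqrt w\,\bigr)^2}{2\pi(1+\alpha(E)^2)(r_\ell-n_\ell s)}<1.
\end{equation}
\end{proposition}

The proof occupies the next three subsections. In them, constants may depend on $u$, $\Omega$ and $\alpha$.

\subsection{Removal of zeros and existence of a maximizer}

By Sard's theorem, we may subtract a small regular value from the given function and obtain a function $u$ with isolated zeros for which \eqref{eq:target} still fails. Write
\[
U:=|u|^2,\qquad q:=|u|^2-4|\db u|^2.
\]
Choose a closed disk that contains $\Omega$ and has no zero of $u$ on its boundary. Let $K$ be this disk minus the open disks of radius $\rho$ centered at the finitely many zeros inside it. For small $\rho$, the set $K$ is compact with smooth boundary, and $U>0$ on $K$.

By \eqref{eq:submod}, $P_U(\Omega\cap K)\leq P_U(\Omega)+C\rho$, and clearly $|\Omega\setminus K|\leq C\rho^2$. We can therefore fix $\rho>0$ and $\eta>0$ so small that the functional
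\[
\mathcal F(E):=\int_E(q-\eta)-\alpha(E)P_U(E)
\]
is positive at $\Omega\cap K$.

We maximize $\mathcal F$ over the sets $E\subset K$ of finite perimeter with $0<R_E<j_{0,1}$. Along a maximizing sequence, $\mathcal F$ is bounded below by a positive number. Since $\mathcal F(E)\leq C|E|$, the areas stay away from zero. Positivity of $\mathcal F$ also gives
\[
\tfrac12h(R_E)\,\min_KU\cdot P(E)\leq\alpha(E)P_U(E)\leq C.
\]
Hence the perimeters are bounded. As $P(E)\geq2\pi R_E$, the numbers $h(R_E)$ are bounded too, so $R_E$ stays away from $j_{0,1}$. Compactness, the continuity of $\alpha$ and the lower semicontinuity of $P_U$ now provide a maximizer. From here on it is denoted by $E$.

\subsection{Regularity of the maximizer}

We first claim that, for some $\Lambda>0$,
\begin{equation}\label{eq:quasi}
P_U(E)\leq P_U(F)+\Lambda|E\sd F|
\end{equation}
for every bounded set $F$ of finite perimeter with $|E\sd F|$ small, whether or not $F\subset K$.

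Put $G=F\cap K$, so that $|E\sd G|\leq|E\sd F|$. Maximality gives
\[
\alpha(E)P_U(E)\leq\alpha(G)P_U(G)+C|E\sd F|.
\]
If $P_U(G)\leq P_U(E)$, the Lipschitz property lets us replace $\alpha(G)$ by $\alpha(E)$ at the cost of a larger $C$. Thus $P_U(E)\leq P_U(G)+C|E\sd F|$, and this is trivially true when $P_U(G)>P_U(E)$.

Next, take a smooth compactly supported vector field $X$ with $|X|\leq U$ everywhere and $X=U\nu_K$ on $\partial K$. Then
\[
P_U(F\cup K)\geq\int_{F\cup K}\operatorname{div}X\geq P_U(K)-C|F\setminus K|.
\]
By \eqref{eq:submod}, $P_U(G)\leq P_U(F)+C|F\setminus K|$. Since $|F\setminus K|\leq|E\sd F|$, this proves \eqref{eq:quasi}.

Consider a disk $B_\varrho(z)$ of small radius that meets $K$. On it, $U$ is bounded below and has oscillation $O(\varrho)$, uniformly in $z$. Taking $F=E\setminus B_\varrho(z)$ in \eqref{eq:quasi} gives $P(E;B_\varrho(z))\leq C\varrho$. Replacing $U$ by $U(z)$ in \eqref{eq:quasi} then gives
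\[
P(E;B_\varrho(z))\leq P(F;B_\varrho(z))+C\varrho^2
\qquad\text{if }E\sd F\Subset B_\varrho(z).
\]
For disks disjoint from $K$ this inequality is trivial. By Theorem~\ref{thm:tam}, we may take $E$ to be open with $C^1$ boundary, and then $\overline E\subset K$. Being compact, $\partial E$ is a finite union of disjoint Jordan curves.

Locally, write $E=\{y<f(x)\}$. Apply \eqref{eq:quasi} to the subgraphs of $f\pm t\phi$, with $\phi\in C_c^\infty$, and let $t\to0$:
\[
\left|\int\Bigl(U\frac{f'\phi'}{\sqrt{1+f'^2}}+U_y\sqrt{1+f'^2}\,\phi\Bigr)dx\right|\leq\Lambda\int|\phi|\,dx,
\]
where $U$ and $U_y$ are evaluated at $(x,f(x))$. So $Uf'/\sqrt{1+f'^2}$ is locally Lipschitz. Since $U(x,f(x))$ is positive and $C^1$, we conclude that $f\in C^{1,1}_{\rm loc}$.

\subsection{Inward variations}

Let $w$ be a decrement, and write $\alpha=\alpha(E)$ and $T=P_U(E)$. In the same local chart, let $E_t$ be obtained by replacing $f$ with $f-t\phi$, where $\phi\geq0$ and $t>0$. These sets lie in $E$, so they are competitors even where $\partial E$ touches $\partial K$. Integration by parts gives
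\[
P_U(E_t)=T-t\int(\kappa U+\partial_\nu U)\phi\,dx+o(t).
\]
Together with \eqref{eq:decrement}, this shows that
\[
0\geq\mathcal F(E_t)-\mathcal F(E)\geq t\int\bigl(\eta-q+\alpha(\kappa U+\partial_\nu U)+Tw\bigr)\phi\,dx+o(t).
\]
Therefore
\begin{equation}\label{eq:EL}
q-\alpha(\kappa U+\partial_\nu U)\geq Tw+\eta\quad\text{a.e.\ on }\partial E.
\end{equation}

Put $\omega:=2\bar\nu\,\db u/u$, so that $q/U=1-|\omega|^2$. Applying \eqref{eq:frame} to a local branch of $\log u$, we find
\[
\frac{\partial_\nu U}{U}=2\Rea\omega+2\,\partial_\tau\arg u.
\]
Also $\kappa+2\partial_\tau\arg u=\partial_\tau\arg(\tau u^2)$. After division by $U$, the left side of \eqref{eq:EL} thus equals
\[
1+\alpha^2-|\omega+\alpha|^2-\alpha\,\partial_\tau\arg(\tau u^2).
\]
Dropping the square and using $\eta>0$, we obtain
\[
1+\alpha^2-\alpha\,\partial_\tau\arg(\tau u^2)>\frac{Tw}{U}\quad\text{a.e.\ on }\partial E.
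\]
We integrate over $\Gamma_\ell$ and apply the Cauchy-Schwarz inequality:
\[
2\pi(1+\alpha^2)(r_\ell-n_\ell s)>T\int_{\Gamma_\ell}\frac wU
\geq T\,\frac{\bigl(\int_{\Gamma_\ell}\sqrt w\,\bigr)^2}{\int_{\Gamma_\ell}U}.
\]
Hence $r_\ell>n_\ell s$, and the $\ell$-th term of \eqref{eq:key} is smaller than $T^{-1}\int_{\Gamma_\ell}U$. These numbers add up to one, which proves Proposition~\ref{prop:optimal}.\qed

\section{Parity of the winding numbers}\label{sec:parity}

We now estimate from below the sum that appears in \eqref{eq:key} when $w$ is constant. The result is Lemma~\ref{lem:dichotomy}: the sum is large unless $E$ is connected and its exterior curve behaves as in the disk. Throughout, $E$, $u$, $r_\ell$ and $n_\ell$ are as in Proposition~\ref{prop:optimal}, and $R=R_E$. Each connected component of $E$ has one \emph{exterior} boundary curve, which encloses it.

\begin{lemma}\label{lem:parity}
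Every $n_\ell$ is odd. For each component $E_*$ of $E$,
\[
\sum_{\Gamma_\ell\subset\partial E_*}(n_\ell+1)=2.
\]
\end{lemma}

\begin{proof}
By the theorem of turning tangents, $\tau$ has winding number $1$ along the exterior curve and $-1$ along the other curves of $\partial E_*$. To get $n_\ell$ we add twice the winding number of $u$, so $n_\ell$ is odd. The winding numbers of $u$ along the curves of $\partial E_*$ have sum zero, because $u$ does not vanish on $\overline{E_*}$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $s>0$ satisfy $r_\ell>n_\ell s$ for all $\ell$, and set
\[
S:=\sum_\ell\frac{r_\ell^2}{r_\ell-n_\ell s}.
\]
Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $S\geq R+2s$;
\item[(ii)] $E$ is connected, and its exterior curve has winding number $n_\ell=1$ and length $2\pi r$ with $R\leq r<R+s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r>\max\{0,ns\}$ we have the elementary bounds
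\begin{equation}\label{eq:elem}
\frac{r^2}{r-ns}\geq r+ns,\qquad\text{and}\qquad
\frac{r^2}{r-ns}\geq4ns\geq2(n+1)s\quad\text{if }n\geq1.
\end{equation}
Fix a component $E_*$ with exterior curve $\Gamma_0$, and let $S_*$ be its contribution to $S$. All terms of $S$ are positive. If $n_0\geq1$, the first bound gives $S_*\geq r_0+n_0s$.

Otherwise $n_0\leq-1$, since $n_0$ is odd. By Lemma~\ref{lem:parity}, the numbers $n_\ell+1$ of the other curves of $\partial E_*$ add up to $1-n_0$. By parity again, each of those curves has either $n_\ell+1\leq0$ or $n_\ell\geq1$. The curves of the second kind therefore contribute at least $2(1-n_0)s$ to $S_*$, by \eqref{eq:elem}. It follows that
\[
S_*\geq r_0+n_0s+2(1-n_0)s\geq r_0+3s.
\]

We have shown that $S_*\geq r_0+s$ always, and that $S_*\geq r_0+3s$ unless $n_0=1$. The isoperimetric inequality gives $r_0\geq R_{E_*}$, and the radii $R_{E_*}$ of all components add up to at least $R$. So (i) holds if there are two or more components, or if $n_0\neq1$. In the remaining case $S\geq r_0+s$, and (i) holds unless $r_0<R+s$.
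\end{proof}

\section{The comparison of eigenvalues: proof of Theorems \ref{thm:main} and \ref{thm:robin}}\label{sec:comparison}

Both theorems follow from an inequality that involves no differential equation and no boundary condition. Its proof is given in Section~\ref{sec:proof}.

\begin{theorem}\label{thm:functional}
For every compact interval $I\subset(0,j_{0,1})$ there is $c_I>0$ with the following property. If $\Omega\subset\C$ is a bounded set of finite perimeter with $R_\Omega\in I$, and $u\in C^\infty(\C;\C)$, then
\[
\int_\Omega|u|^2\leq4\int_\Omega|\db u|^2+\bigl(h(R_\Omega)-c_I\A(\Omega)^2\bigr)\int_{\partial^*\Omega}|u|^2.
\]
\end{theorem}

Let $\Omega$ be bounded and Lipschitz with $R_\Omega=R$, and let $kR\in I$. Applying the theorem to the set $k\Omega$ and the function $u(\cdot/k)$ gives
\begin{equation}\label{eq:scaled}
k^2\int_\Omega|u|^2\leq4\int_\Omega|\db u|^2+k\bigl(h(kR)-c_I\A(\Omega)^2\bigr)\int_{\partial\Omega}|u|^2.
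\end{equation}
By density, \eqref{eq:scaled} also holds for the upper component of any spinor in $\mathcal H$.

\subsection{Proof of \eqref{eq:main}}

Put $k(\lambda)=\sqrt{\lambda^2-m^2}$ and $\lambda_\infty=\sqrt{m^2+j_{0,1}^2/R^2}$. On $(m,\lambda_\infty)$, define
\[
H(\lambda):=h\bigl(k(\lambda)R\bigr)-\beta\sqrt{\frac{\lambda+m}{\lambda-m}}.
\]
This function is smooth and strictly increasing. It is negative near $m$ and tends to $+\infty$ at $\lambda_\infty$. Let $\lambda_*$ be its zero and $k_*=k(\lambda_*)$. In polar coordinates $z=\varrho e^{\ii\vartheta}$, the pair
\begin{equation}\label{eq:disk}
u_*=J_0(k_*\varrho),\qquad v_*=\frac{\ii k_*}{\lambda_*+m}e^{\ii\vartheta}J_1(k_*\varrho)
\end{equation}
solves the eigenvalue equation, and $H(\lambda_*)=0$ is exactly \eqref{eq:bc} on $\partial B_R$. Thus $\lambda_*$ is an eigenvalue of the disk.

Let $\lambda=\lambda_1^+(\Omega;m,\beta)$. By Lemma~\ref{lem:scalar}, $\lambda>m$. If $\lambda<\lambda_\infty$, we compare \eqref{eq:scalar} with \eqref{eq:scaled} for $k=k(\lambda)$ and divide by $k\int_{\partial\Omega}|u|^2>0$. This gives
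\begin{equation}\label{eq:H}
H(\lambda)\geq c_I\A(\Omega)^2\quad\text{for any compact interval $I\subset(0,j_{0,1})$ containing }k(\lambda)R.
\end{equation}
Hence $\lambda\geq\lambda_*$ in all cases. Taking $\Omega=B_R$ shows that $\lambda_*=\lambda_1^+(B_R;m,\beta)$.

Now fix $\lambda^*\in(\lambda_*,\lambda_\infty)$ and $I=[k_*R,k(\lambda^*)R]$. If $\lambda\leq\lambda^*$, then \eqref{eq:H} gives
\[
(\lambda-\lambda_*)\max_{[\lambda_*,\lambda^*]}H'\geq c_I\A(\Omega)^2.
\]
If $\lambda>\lambda^*$, then $\lambda-\lambda_*\geq\frac14(\lambda^*-\lambda_*)\A(\Omega)^2$, since $\A<2$. This proves \eqref{eq:main}.

If $\lambda=\lambda_*$, then $\Omega$ agrees almost everywhere with a disk. A Lipschitz open set is the interior of its closure, so $\Omega$ is that disk.

\subsection{The $\bar\partial$-Robin inequality}

Let $k_a\in(0,j_{0,1}/R)$ be the unique solution of $k_ah(k_aR)=a$. Testing \eqref{eq:mu} with $J_0(k_a|z|)$ gives $\mu_{B_R}(a)\leq k_a^2$.

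Fix a compact interval $I\subset(0,j_{0,1})$ with $k_aR$ in its interior, and put $k=k_a+c'\A(\Omega)^2$. If $c'=c'(a,R)>0$ is small, then $kR\in I$ and $kh(kR)\leq a+kc_I\A(\Omega)^2$. So \eqref{eq:scaled} gives
\[
\mu_\Omega(a)\geq k^2\geq k_a^2+2k_ac'\A(\Omega)^2.
\]
In particular $\mu_{B_R}(a)=k_a^2$, and the inequality of Theorem~\ref{thm:robin} follows.

\subsection{Optimality of the exponent}

Let $M_t=\operatorname{diag}(e^t,e^{-t})$, and consider the ellipses $\Omega_t=M_tB_R$ of area $\pi R^2$. The overlap of two centrally symmetric convex sets is largest when their centers coincide, so $\A(\Omega_t)\geq c|t|$ for small $t$. It suffices to show that both eigenvalue deficits are $O(t^2)$.

The quotient in \eqref{eq:mu} for the real function $J_0(k_a|M_t^{-1}z|)$ on $\Omega_t$ is smooth in $t$. It is also even, because changing the sign of $t$ amounts to a rotation by $\pi/2$. Hence $\mu_{\Omega_t}(a)\leq\mu_{B_R}(a)+Ct^2$.

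For the Dirac operator, put $u_t=u_*\circ M_t^{-1}$ and
\[
Q(t,\lambda):=4\int_{\Omega_t}|\db u_t|^2+\beta(\lambda+m)\int_{\partial\Omega_t}|u_t|^2-(\lambda^2-m^2)\int_{\Omega_t}|u_t|^2.
\]
This function is smooth and even in $t$. By \eqref{eq:scalar} and \eqref{eq:balance},
\[
Q(0,\lambda_*)=0,\qquad \partial_\lambda Q(0,\lambda_*)=-(\lambda_*+m)\int_{B_R}(|u_*|^2+|v_*|^2)<0.
\]
So $Q(t,\lambda_*+Ct^2)<0$ for a suitable $C$ and all small $t\neq0$.

The function $\lambda\mapsto\mu_{\Omega_t}(\beta(\lambda+m))-(\lambda^2-m^2)$ is continuous, since $\mu_{\Omega_t}$ is concave. We have just seen that it is negative at $\lambda_*+Ct^2$. It is non-negative at $\lambda_*$ by the preceding subsection, because $k_*h(k_*R)=\beta(\lambda_*+m)$. It therefore vanishes at some $\lambda\in[\lambda_*,\lambda_*+Ct^2]$.

Put $a=\beta(\lambda+m)$. By \cite[Theorems 1.1 and 1.2]{Duran}, there is $u\neq0$ with $u,\db u\in H^1(\Omega_t)$ such that $-\Delta u=\mu_{\Omega_t}(a)u$ in $\Omega_t$ and $2\bar\nu\db u+au=0$ on $\partial\Omega_t$. Then $(u,-2\ii\db u/(\lambda+m))^\top$ is an eigenspinor with eigenvalue $\lambda$. Thus $\lambda_1^+(\Omega_t;m,\beta)\leq\lambda_*+Ct^2$, which completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:robin}.

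\section{Proof of Theorem \ref{thm:functional}}\label{sec:proof}

We apply Proposition~\ref{prop:optimal} with $h(R_E)$ lowered by a small multiple of a moment deficit. Without this perturbation, the argument of Section~\ref{sec:unperturbed} alone proves the theorem with $c_I=0$. The remaining subsections show that the strict isoperimetric gain absorbs the perturbation.

\subsection{The penalized coefficient}

Let $\zeta(z)=\min\{|z|^2,100\}$. For bounded sets with $0<R_E<j_{0,1}$, define
\[
\Psi(E):=\inf_{b\in\C}\int_E\zeta(z-b)-\frac{|E|^2}{2\pi}.
\]
The subtracted term equals $\int_{B_{R_E}}\zeta$.

\begin{lemma}\label{lem:Psi}
The functional $\Psi$ has the following properties.
\begin{enumerate}
\item[(a)] $\frac1{8\pi}|E|^2\A(E)^2\leq\Psi(E)\leq100|E|$, and $|\Psi(E)-\Psi(F)|\leq110|E\sd F|$.
\item[(b)] If $E$ has diameter at most $10$ and barycenter $b$, then
\[
\Psi(E)=\int_E|z-b|^2-\frac{|E|^2}{2\pi}.
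\]
Moreover, for $E'\subset E$ with $|E\setminus E'|\to0$,
\[
\Psi(E')=\Psi(E)-\int_{E\setminus E'}\bigl(|z-b|^2-R_E^2\bigr)+O(|E\setminus E'|^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The upper bound and the Lipschitz bound in (a) are immediate from $0\leq\zeta\leq100$ and $j_{0,1}^2<10$. For the lower bound, fix $b$ and put $D=B_{R_E}(b)$ and $\sigma=|D\setminus E|=|E\setminus D|\geq\frac12|E|\A(E)$. Since $\zeta(z-b)\geq R_E^2$ outside $D$,
\[
\int_E\zeta(z-b)-\int_D\zeta(z-b)\geq\int_{D\setminus E}\bigl(R_E^2-|z-b|^2\bigr)\geq\frac{\sigma^2}{2\pi}.
\]
The last integral is smallest when $D\setminus E$ is an annulus adjacent to $\partial D$, which gives the final inequality.

For (b), projecting a center onto the closed convex hull of $E$ does not increase its distance to any point of $E$. For centers in this hull the truncation in $\zeta$ is inactive, so the barycenter is optimal. The same applies to $E'$, whose barycenter $b'$ satisfies $|b'-b|=O(|E\setminus E'|)$. The expansion follows from
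\[
\int_{E'}|z-b'|^2=\int_{E'}|z-b|^2-|E'|\,|b'-b|^2.\qedhere
\]
\end{proof}

Fix $\chi\in C_c^\infty((0,j_{0,1}))$ with $0\leq\chi\leq1$ and $\chi=1$ on $I$. Set
\[
\alpha(E):=h(R_E)-\eps\chi(R_E)\Psi(E).
\]
From now on, the positive constants $c$ and $C$, the implied constants and the smallness of $\eps>0$ depend only on $\chi$. For small $\eps$, the coefficient $\alpha$ is admissible. By Lemma~\ref{lem:Psi}(a), Theorem~\ref{thm:functional} follows once we prove \eqref{eq:target} for this $\alpha$.

Suppose that \eqref{eq:target} fails. Take $E$, $r_\ell$, $n_\ell$ and $s$ from Proposition~\ref{prop:optimal}, and let $S$ be the sum in Lemma~\ref{lem:dichotomy}. Write $R=R_E$, $h=h(R)$ and $s_0=s_0(R)$. By \eqref{eq:bessel}, the derivative of $h(R_E)$ with respect to area is
\begin{equation}\label{eq:w0}
w_0:=\frac{h'(R)}{2\pi R}=\frac{(1+h^2)(R-s_0)}{2\pi R^2}>0.
\end{equation}
For a constant decrement $w$, inequality \eqref{eq:key} reads
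\begin{equation}\label{eq:const}
S<\frac{1+\alpha(E)^2}{2\pi w}.
\end{equation}

\subsection{The unperturbed case}\label{sec:unperturbed}

Assume that $R\notin\operatorname{supp}\chi$. Then $\alpha(E)=h$, $s=s_0$, and $w_0$ is a decrement. So \eqref{eq:w0} and \eqref{eq:const} give
\[
S<\frac{R^2}{R-s_0}.
\]
Alternative (i) of Lemma~\ref{lem:dichotomy} contradicts this, by \eqref{eq:bessel}. In alternative (ii), the exterior curve alone gives $S\geq r^2/(r-s_0)\geq R^2/(R-s_0)$, by Lemma~\ref{lem:bessel}. This is again a contradiction.

\subsection{Reduction to one exterior curve}

It remains to treat $R\in\operatorname{supp}\chi$. By Lemma~\ref{lem:Psi}(a), we have $\alpha(E)=h+O(\eps)$ and $s=s_0+O(\eps)$, and the constant $w_0-C\eps$ is a decrement. Hence \eqref{eq:const} gives
\[
S<\frac{R^2}{R-s_0}+C\eps.
\]
The continuous function $R+2s_0-R^2/(R-s_0)$ has a positive minimum on the compact set $\operatorname{supp}\chi$. For small $\eps$, alternative (i) of Lemma~\ref{lem:dichotomy} is therefore impossible.

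So $E$ is connected, and its exterior curve $\Gamma$ has winding number $1$ and length $2\pi r$, where
\[
\delta:=r-R\in[0,\tfrac12].
\]
Here we used $s\leq\frac12$. The diameter of $E$ is at most $\pi r<10$. Let $b$ be the barycenter of $E$, and put $g(z)=|z-b|^2-R^2$. By Lemma~\ref{lem:Psi}(b), the function
\begin{equation}\label{eq:w}
w(z):=w_0-\eps\frac{\chi'(R)\Psi(E)}{2\pi R}-\eps\chi(R)g(z)
\end{equation}
satisfies \eqref{eq:decrement}. It is positive on $\overline E$ for small $\eps$, so it is a decrement.

\subsection{Estimates in terms of the isoperimetric deficit}

The next lemma is a variant of Hurwitz's Fourier proof of the isoperimetric inequality. Although $g$ is only of size $\sqrt\delta$ on $\Gamma$, its mean is of size $\delta$. This cancellation gives the exponent $2$.

\begin{lemma}\label{lem:fourier}
We have $\displaystyle\Psi(E)+\max_\Gamma g^2+\Bigl|\int_\Gamma g\Bigr|\leq C\delta$.
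\end{lemma}

\begin{proof}
Let $F\supset E$ be the region enclosed by $\Gamma$. Parametrize $\Gamma$ counterclockwise with constant speed $r$, as $\gamma(t)=\sum_{n\in\mathbb Z}\gamma_ne^{\ii nt}$ for $t\in[0,2\pi]$. Then
\[
r^2=\sum n^2|\gamma_n|^2,\qquad \pi R^2\leq|F|=\pi\sum n|\gamma_n|^2\leq\pi r^2.
\]
Since $n^2\leq2(n^2-n)$ for $n\neq0,1$, it follows that
\begin{equation}\label{eq:fourier}
\sum_{n\neq0,1}n^2|\gamma_n|^2\leq C\delta,\qquad
\bigl||\gamma_1|^2-R^2\bigr|\leq C\delta,\qquad |F\setminus E|\leq C\delta.
\end{equation}
By the Cauchy-Schwarz inequality, $|\gamma(t)-\gamma_0-\gamma_1e^{\ii t}|\leq C\sqrt\delta$ for all $t$. So the linear homotopy from $\gamma$ to the circle $\gamma_0+\gamma_1e^{\ii t}$ stays in the set
\[
N:=\bigl\{z:\ \bigl||z-\gamma_0|-R\bigr|\leq C\sqrt\delta\bigr\}.
\]
The two curves have the same index about every point outside $N$. With $D=B_R(\gamma_0)$, we obtain
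\[
\Gamma\subset N,\qquad E\sd D\subset N\cup(F\setminus E).
\]
In particular $|E\sd D|\leq C\sqrt\delta$. As $|z-\gamma_0|\leq10$ on $F\cup D$ and $|E|=|D|$, this yields $|b-\gamma_0|\leq C\sqrt\delta$. Consequently $|g|\leq C\sqrt\delta$ on $\Gamma$. Next,
\[
\Psi(E)\leq\int_E|z-\gamma_0|^2-\int_D|z-\gamma_0|^2
=\int_{E\sd D}\bigl||z-\gamma_0|^2-R^2\bigr|\leq C\sqrt\delta\,|N|+C|F\setminus E|\leq C\delta.
\]
Finally, Parseval's identity and \eqref{eq:fourier} give
\[
\frac1{2\pi r}\int_\Gamma g=|\gamma_0-b|^2+\sum_{n\neq0}|\gamma_n|^2-R^2=O(\delta).\qedhere
\]
\end{proof}

\subsection{Conclusion}

Write $w=w_0(1+\xi)$ in \eqref{eq:w}. By Lemma~\ref{lem:fourier}, $\int_\Gamma\xi=O(\eps\delta)$ and $\max_\Gamma\xi^2=O(\eps^2\delta)$. Since $\sqrt{1+\xi}=1+\xi/2+O(\xi^2)$, we get
\[
\int_\Gamma\sqrt w=2\pi r\sqrt{w_0}\,\bigl(1+O(\eps\delta)\bigr).
\]
The same lemma gives $\alpha(E)=h+O(\eps\delta)$. As $r-s_0\geq R/2$, it follows that
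\[
(1+\alpha(E)^2)(r-s)=(1+h^2)(r-s_0)\bigl(1+O(\eps\delta)\bigr).
\]
We keep only the term of $\Gamma$ in \eqref{eq:key} and use \eqref{eq:w0}:
\[
1>\frac{R-s_0}{R^2}\cdot\frac{r^2}{r-s_0}\,(1-C\eps\delta).
\]
By Lemma~\ref{lem:bessel} and compactness, the derivative of $r^2/(r-s_0)$ has a positive lower bound for $R\in\operatorname{supp}\chi$ and $R\leq r\leq R+\frac12$. Therefore
\[
1>(1+c\delta)(1-C\eps\delta).
\]
For small $\eps$, the right side is at least $1$ for every $\delta\in[0,\frac12]$. This contradiction proves \eqref{eq:target}, and with it Theorem~\ref{thm:functional}.\qed

\end{document}
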